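\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\title{Kawamata's theorem without abundance hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\Sym}{\operatorname{Sym}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $H$ be a nef divisor on a log canonical pair $(X,B)$ such that
$H-(K_X+B)$ is nef. We prove that $H$ is semi-ample if and only if it is
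torsion on every one-dimensional subscheme on which it is numerically
trivial. This replaces the abundance hypotheses of Kawamata's theorem
by a necessary and sufficient condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper removes the abundance hypotheses from Kawamata's theorem
\cite{Ka}. In the form proved by Fujino \cite[Theorem 1.1]{F}, that
theorem concerns a relatively nef divisor $H$ on a klt pair $(X,B)$. It
assumes that $H-(K_X+B)$ is relatively nef and abundant, and that for
some $a>1$ the divisor $aH-(K_X+B)$ has, on the generic fiber,
$\kappa\geq0$ and the same numerical dimension as $H-(K_X+B)$. The
conclusion is that $H$ is relatively semi-ample. We keep only the
nefness assumptions, allow lc singularities, and determine exactly when
the conclusion holds.

\begin{thm}\label{main}
Let $(X,B)$ be an lc pair and $\pi:X\to S$ a proper surjective morphism
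of normal varieties. Let $H$ be a $\Q$-Cartier divisor on $X$ such that
\begin{itemize}
\item[(a)] $H$ is $\pi$-nef, and
\item[(b)] $H-(K_X+B)$ is $\pi$-nef.
\end{itemize}
Then $H$ is $\pi$-semi-ample if and only if
\begin{itemize}
\item[(T)] $H|_C$ is torsion for every one-dimensional closed subscheme
$C\subset X$ such that $\pi(C)$ is a finite set and $H|_C\equiv0$.
\end{itemize}
If $(X,B)$ is klt, it is enough to check {\rm(T)} on a very general
fiber of $\pi$.
\end{thm}

The schemes $C$ may be reducible and non-reduced. No multiple of $H$ or
of $H-(K_X+B)$ is assumed to have a section. The case in which (T) is
vacuous already contains the conjectures of Serrano and
Campana--Peternell on strictly nef divisors (Corollary \ref{strict}).

Earlier extensions of Kawamata's theorem retain an abundance
hypothesis. Fujino and Gongyo \cite{FG} treated nef and log abundant
log canonical divisors, and Chaudhuri \cite{Ch} treated generalized klt
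pairs. For generalized lc pairs even log abundance is not sufficient,
and Xie \cite{X} proved semi-ampleness when $H-(K_X+B)$ is log big.
The strongest recent results are two preprints of OpenAI. The first
\cite{O1} proves log abundance, which makes the condition on
$aH-(K_X+B)$ superfluous for projective klt pairs. The second \cite{O2}
proves that, for a projective klt pair with $K_X+B$ pseudo-effective,
(a) and (b) make $H$ numerically equivalent to a semi-ample divisor.
They leave open the case where $K_X+B$ is not pseudo-effective and
$H-(K_X+B)$ is not known to be abundant, for example $H=-K_X$. We do not
use these two theorems, and we do not reprove them.

We do borrow ideas from \cite{O1}. The $\mathbb P^1$-bundle over
$X\times X$ in Section \ref{general}, the bound for its Seshadri
constant, and the passage from correspondences to birational self-maps
come from there. The Wronskian proof of that bound is due to Cao and
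P\u aun \cite{CaP}. Our successive minima are a variant of those in
\cite{AI} and \cite{FL}; compare also \cite{HK}. Moving a fiber out of a
divisor through its thickenings goes back to Miyaoka \cite{Mi}, and a
torsion condition on nodal curves is used for Hodge bundles in
\cite{BFMT}. The main new points are the two uses of (T), in Lemma
\ref{mono} and Proposition \ref{effective}, the control of the canonical
class in Proposition \ref{gap}, and the use of inversion on an algebraic
group at the end of Section \ref{general}.

The paper is arranged as follows. In Section \ref{proof} we deduce
Theorem \ref{main} from a criterion for abundance. Section \ref{app} is
an appendix that states the results we quote. The criterion is proved in
Sections \ref{eff} and \ref{general}. Section \ref{comments} contains
examples showing that the hypotheses are needed.

We work over $\C$, and divisors have rational coefficients. A
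$\Q$-Cartier divisor is identified with its pull-backs to higher models,
that is, with a b-divisor. We write $D\preceq D'$ if $D'-D$ is
pseudo-effective. A divisor class is \emph{movable} if it is a limit of
push-forwards of nef classes from higher models. A curve class is
\emph{movable} if it is non-negative on pseudo-effective divisors. We
use generalized pairs as in \cite{BZ}, and Nakayama's decomposition
$D=P_\sigma(D)+N_\sigma(D)$ as in \cite{N}.

\section{Proof of the main theorem}\label{proof}

If $L$ is nef and not big on a projective $n$-fold, with numerical
dimension $\nu=\nu(L)$, and $A$ is nef and big, we call
$\alpha=L^\nu A^{n-\nu-1}$ a \emph{test class} of $L$. It is movable and
$L\cdot\alpha=0$. The following theorem is proved in Sections \ref{eff}
and \ref{general}.

\begin{thm}[Abundance criterion]\label{crit}
Let $X$ be a smooth projective variety, $\Delta$ a boundary with simple
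normal crossing support, and $M$ a nef divisor such that
$N=K_X+\Delta+M$ is pseudo-effective. Let $L$ be a nef divisor which is
not big and satisfies {\rm(T)}. If $N\cdot\alpha=0$ for some test class
$\alpha$ of $L$, then $L$ is abundant.
\end{thm}

We need two lemmas on (T). They do not depend on Theorem \ref{crit}.

\begin{lem}\label{formal}
Let $L$ satisfy {\rm(T)} on a scheme $X$ projective over $S$.
\begin{itemize}
\item[(1)] If $F\subset X$ is a closed set with finite image in $S$ and
$L|_F\equiv0$, then some $\cO(mL)$, $m>0$, has a generator on the formal
completion of $X$ along $F$.
\item[(2)] Condition {\rm(T)} is preserved by pull-backs and by sums of
nef divisors. If $L=f^*L'$ with $f$ projective and $f_*\cO=\cO$, then
$L'$ satisfies {\rm(T)}.
\item[(3)] If $L$ is nef and $L\sim G-G'$, where $G,G'$ are disjoint
effective Cartier divisors, then $G$ is nef and satisfies {\rm(T)}.
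\end{itemize}
\end{lem}

\begin{proof}
(1) For a projective scheme $Y$ with nilradical $\mathfrak n$, the kernel
of $\operatorname{Pic}Y\to\operatorname{Pic}Y_{\rm red}$ is
$H^1(1+\mathfrak n)\simeq H^1(\mathfrak n)$, which is torsion-free. So
the order of a torsion line bundle depends only on its restriction to
$Y_{\rm red}$. Generators on all thickenings of $F$ can be chosen
compatibly, by the Mittag-Leffler condition. It is therefore enough to
show that $L$ is torsion on each closed subscheme $Y$ supported in $F$.

We use induction on $\dim Y$, and may assume $\dim Y\geq2$. Embed $Y$ in
$\mathbb P^e$. The union $\Sigma$ of the supports of
$\mathcal Ext^i(\cO_Y,\omega_{\mathbb P^e})$ for $i=e-1,e$ has dimension
$\leq1$ and contains the associated subvarieties of dimension $\leq 1$.
Choose a form $h$ of degree $d$ which vanishes on $\Sigma$ and on no
other associated subvariety. By induction some $\cN=\cO_Y(mL)$ is trivial
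on all the schemes $Y_a=\{h^a=0\}$. For $a\gg0$, the kernel $\cN_a$ of
$\cN\to\cN|_{Y_a}$ is $\mathcal G(-ad)$, where $\mathcal G$ is $\cN$
modulo its $h$-power torsion, and $H^1(\cN_a)$ is dual to
$H^0(\mathcal Ext^{e-1}(\mathcal G,\omega_{\mathbb P^e})(ad))$. This
$\mathcal Ext$ sheaf is supported in $\Sigma$, so it is killed by a power
of $h$. Hence $H^1(\cN_b)\to H^1(\cN_a)$ is zero for $b\gg a$, and the
restriction to $Y_a$ of a generator on $Y_b$ extends to $Y$. The
extension is non-zero on each component of $Y_{\rm red}$. It has no zeros
because $\cN\equiv0$.

(2) The first assertion is clear. For the second, apply (1) to the
inverse image of a curve and use the theorem on formal functions.

(3) We have $\cO(G)\simeq\cO(L)$ near $G$, so $G$ is nef. A connected
$G$-trivial curve is either contained in the support of $G$ or disjoint
from it. This gives (T).
\end{proof}

For the second lemma, let $L$ be a line bundle satisfying (T) on a
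projective scheme, and $\mathcal T$ a finite set of normal subvarieties.
For each $T\in\mathcal T$ suppose given a dominant rational map
$\varphi_T:T\dashrightarrow Z_T$ with irreducible general fibers to a
normal projective variety, a nef and big line bundle $L_T$ on $Z_T$, and
an isomorphism between the pull-backs of $L$ and $L_T$ to the normalized
graph $\widetilde T$. Whenever $T'\subset T$, we assume that $\varphi_T$
is defined at the generic point of $T'$ and induces a map
$Z_{T'}\dashrightarrow Z_T$. Then $L_T$ pulls back to $L_{T'}$, so this
map is generically finite onto its image. A \emph{link} is a birational
map $Z_{T'}\dashrightarrow Z_{T''}$ over $Z_T$, where $T',T''\subset T$,
together with the induced identification of $L_{T'}$ and $L_{T''}$.

\begin{lem}\label{mono}
The links generate a finite groupoid.
\end{lem}

\begin{proof}
There are finitely many links, so the group $\Gamma_0$ of loops at an
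object $(Z,L_Z)$ is finitely generated. We must show that it is finite.
After taking a power of $L$, the system $|L_Z|$ maps $Z$ birationally
onto a variety $Z_0$, and $\Gamma_0\subset GL(H^0(L_Z))$. Let $\Gamma$ be
its Zariski closure.

The fixed part $E$ of $|L_Z|$ is a $\Gamma_0$-invariant Cartier
b-divisor. It descends to the blow-up of some ideal $\mathfrak a$ on
$Z_0$. The ideal $\mathfrak b=\sum_{\gamma\in\Gamma_0}\gamma\mathfrak a$
is $\Gamma$-invariant. At each point of an equivariant resolution of the
blow-up of $\mathfrak b$, one of the ideals $\gamma\mathfrak a$ generates
$\mathfrak b$ and so is invertible. Thus $E$ descends to this model. We
may therefore assume that $Z$ is smooth and that $\Gamma$ acts on
$(Z,L_Z)$. We transport this model to the objects connected with $Z$.

\emph{If $g\in\Gamma_0$ fixes $z\in Z$, then some power of $L_Z$ has a
$g$-invariant formal generator at $z$.} To see this, consider a link
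$Z_{T'}\simeq Z_{T''}$ over $Z_T$ sending $z'$ to $z''$. The total
transform $Q\subset Z_T$ of $z'$ is $L_T$-trivial, so its inverse image in
$\widetilde T$ maps onto an $L$-trivial closed set $F\subset T$. By the
theorem on formal functions, a formal generator of $L^m$ along $F$
descends to formal generators along $Q$, at $z'$, and at $z''$. The last
two are pull-backs of the first, so they correspond under the link. Now
write $g$ as a product of links, follow $z$ along them, and apply Lemma
\ref{formal} (1) to the union of the resulting sets $F$.

Suppose that $g$ has infinite order. After taking a power, the closure
$\Gamma_g$ of $\langle g\rangle$ is connected, commutative and
non-trivial. A $g$-invariant formal generator is $\Gamma_g$-invariant. If
$\Gamma_g$ contains a $\Gm$, then each component of $Z^{\Gm}$ contains a
$\Gamma_g$-fixed point by Borel's theorem. So $\Gm$ acts trivially on the
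fibers of $L_Z$ over $Z^{\Gm}$. Taking limits at $0$ and $\infty$ along a
general orbit, we see that all weights on $H^0(L_Z)$ are zero, which is
absurd. Hence $\Gamma_g=\mathbb G_a$. On the normalization $\mathbb P^1$
of a general orbit closure, $L_Z$ has positive degree. Every invariant
formal section at $\infty$ is a constant multiple of the invariant
generator over $\mathbb A^1$, and so vanishes at $\infty$. This is again
a contradiction. Thus $\Gamma_0$ is a finitely generated linear torsion
group, and it is finite by Schur's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The necessity of (T) is clear. For the converse we may assume that $S$
is affine and that $\pi$ has connected fibers. We prove, by induction on
the dimension, that the assertion also holds for every nef
$H=K_X+B+M_X$, where $(X,B+M)$ is a generalized lc pair projective over
$S$.

\step1 In either setting, on a log resolution $Y$ projective over $S$ we
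can write $H=K_Y+\Delta-E+M$. Here $M$ is nef, $\Delta$ is a boundary,
and $E\geq0$ is exceptional over $X$ and has no common component with
$\Delta$. The negativity lemma gives $N_\sigma(cH+E)=E$ for $c>0$. By
\ref{mmp} we can contract $E$ without changing the b-divisor $H$. So we
may assume that $(X,B+M)$ is $\Q$-factorial, generalized dlt and
projective over $S$, with $H=K_X+B+M_X$. In the klt case
$\lfloor B\rfloor=0$. Condition (T) is preserved by Lemma \ref{formal}.

\step2 We reduce to the case where $H$ is big over $S$. If it is not,
apply Theorem \ref{crit} on a log resolution of a very general fiber,
with $L=H$ and with $A$ pulled back from an ample divisor on that fiber.
The divisor $N$ is $H$ plus an effective exceptional divisor, so
$N\cdot\alpha=0$. Hence $H$ is abundant over $S$. By
\cite[Proposition 6-1-3]{KMM} there is a rational fibration
$f:X\dashrightarrow Z$ over $S$ with $H\sim_\Q f^*L$ as b-divisors, where
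$L$ is nef and big over $S$. A general point of $Z$ lies on no
$L$-trivial curve in a fiber over $S$. So $f$ is a proper morphism over a
dense open subset of $Z$, and \ref{cbf} applies to its normalized graph.
On a sufficiently high model $Z$ we get $L\sim_\Q K_Z+B_Z+M_Z$.

We may assume that each prime divisor of $X$ dominates either $Z$ or a
divisor of $Z$. In the second case the latter divisor has non-negative
coefficient in $B_Z$, because $B\geq0$. Thus the negative part $E_Z$ of
$B_Z$ pulls back to a divisor exceptional over $X$. Therefore $mE_Z$ is
fixed in $|m(cL+E_Z)|$, and $N_\sigma(cL+E_Z)=E_Z$. We contract $E_Z$ by
\ref{mmp} and replace $(X,H)$ by the resulting model of $(Z,L)$.

\step3 Now $H$ is nef and big over $S$. There is $\Theta\geq0$ such that
$2H-(K_X+\Theta)$ is ample and the non-lc scheme of $(X,\Theta)$ is the
reduced scheme $\lfloor B\rfloor$ (\cite[Lemma 2.4]{X}). By the base
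point free theorem \cite[Theorem 13.1]{F2}, $H$ is semi-ample as soon as
$H|_{\lfloor B\rfloor}$ is. This finishes the klt case.

\step4 By adjunction and induction, $H$ is semi-ample on each stratum $T$
of $\lfloor B\rfloor$. After taking a multiple, $H|_T$ is the pull-back of
an ample line bundle $L_T$ by a contraction $T\to Z_T$. Let $Z_T^j$ be
as in \ref{springs}. Call $T$ \emph{essential} if no smaller stratum
dominates $Z_T$. The isomorphisms $Z_{T'}\simeq Z_{T''}$ over $Z_T$, for
essential $T',T''\subset T$, generate a groupoid acting on the line
bundles. It is finite. Indeed, the objects in one connected component
have the same image in $S$. The countably many arrows are distinguished
by their restrictions over a very general point of that image, and Lemma
\ref{mono} applies to the components of the fibers of the strata there.

A \emph{$j$-system} is a family of sections
$\sigma_T\in H^0(Z_T^j,L_T^m)$ compatible with all the maps
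$Z_{T'}\to Z_T$. We show by induction on $j$ that the $j$-systems have no
common zero. Take a $(j-1)$-system $\sigma$. In each connected component
of the groupoid whose objects have dimension $j$, choose an object
$Z_{T_0}$, with finite group $\Gamma_0$. The section $\sigma_{T_0}$ is
$\Gamma_0$-invariant. After replacing $\sigma$ by a power, it extends to
$Z_{T_0}$, and by averaging it extends invariantly. Transport the
extension to the other objects. By \ref{springs} (2), this defines a
section on the normalization of each $j$-dimensional center of each
$Z_T$. By \ref{springs} (1), these sections glue with $\sigma_T$ to form
a $j$-system. Moreover, starting from $\sigma=0$ and using a norm, we can
make the extension non-zero at any given point of
$Z_{T_0}\setminus Z_{T_0}^{j-1}$. This completes the induction.

For large $j$, a $j$-system defines a section on the seminormal scheme
$\lfloor B\rfloor$. Hence $H|_{\lfloor B\rfloor}$ is semi-ample.
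\end{proof}

\begin{cor}
Let $(X,B)$ be a complete lc pair with $-(K_X+B)$ nef. Then $-(K_X+B)$ is
semi-ample if and only if it is semi-ample on every one-dimensional
closed subscheme.
\end{cor}

\begin{cor}\label{strict}
Let $(X,B)$ be a complete lc pair. If $H$ is strictly nef and
$H-(K_X+B)$ is nef, then $H$ is ample. In particular, let $X$ be a smooth
projective $n$-fold. If $-K_X$ is strictly nef, then $X$ is Fano. If $L$
is a strictly nef Cartier divisor, then $K_X+tL$ is ample for $t>n+1$.
\end{cor}

For the last assertion, $K_X+tL$ is strictly nef by the cone theorem
(see \cite{Se}).

\section{Appendix: Review of the quoted results}\label{app}

\begin{say}[Minimal model program, cf.~{\cite[Lemma 4.4]{BZ}}]\label{mmp}
Let $Y$ be smooth and projective over an affine variety $S$. Let $\Delta$
be a boundary with simple normal crossing support, $M$ a nef divisor, and
$L$ a nef Cartier divisor. Put $N=K_Y+\Delta+M+tL$ with $t>2\dim Y$.
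Assume either that $N$ is the sum of a nef and an effective divisor, or
that $S$ is a point and $Y$ is not covered by $L$-trivial curves.
\emph{Then $N$ is pseudo-effective, and finitely many $L$-trivial steps
of a $(K_Y+\Delta+M)$-MMP contract exactly the components of
$N_\sigma(N)$.} The result is $\Q$-factorial and generalized dlt, and $L$
descends to it as a Cartier divisor.

Indeed, run the $(N+\varepsilon A)$-MMP with scaling of an ample divisor
$A$. It terminates by \cite{BCHM}. Each ray is negative for
$K_Y+\Delta+M+\varepsilon A$, which is the class of a klt pair. So the ray
has length $\leq2\dim Y$, and it must be $L$-trivial. Our assumption
excludes a Mori fiber space. Finally, $N_\sigma(N+\varepsilon A)$ and
$N_\sigma(N)$ have the same support for small $\varepsilon$.
\end{say}

\begin{say}[Canonical bundle formula, {\cite[Theorem 2.20]{FS}}]\label{cbf}
Let $(Y,B+M)$ be generalized sub lc and projective over $S$. Let
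$f:Y\to Z$ be a contraction over $S$ with $K_Y+B+M_Y\sim_\Q f^*L$, and
assume $B\geq0$ over the generic point of $Z$. On sufficiently high
smooth models of $Z$ we have $L\sim_\Q K_Z+B_Z+M_Z$ with $M_Z$ nef over
$S$, and we may take $B_Z$ with simple normal crossing support. The
coefficient of a prime divisor $P$ in $B_Z$ is one minus the generalized
lc threshold of $f^*P$ over its generic point. It is $\leq1$, and $<1$ in
the sub klt case.
\end{say}

\begin{say}[Centers and springs]\label{springs}
Let $(T,B+M)$ be generalized dlt, and $T\to Z_T$ a contraction over which
$K_T+B+M_T\sim_\Q0$. For a stratum $T'\subseteq T$, let
$T'\to Z_{T'}\to Z_T$ be the Stein factorization. The images of the
strata, including $Z_T$, are called centers. Let $Z_T^j$ be the reduced
union of the centers of dimension $\leq j$.
\begin{itemize}
\item[(1)] $Z_T^j$ is seminormal, $Z_T^j\setminus Z_T^{j-1}$ is normal,
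and the inverse image of $Z_T^j$ in $Z_{T'}$ is the set $Z_{T'}^j$.
\item[(2)] As $T'$ runs over the minimal strata dominating a center $W$,
the varieties $Z_{T'}$ are Galois over $W$ and mutually isomorphic over
$W$.
\end{itemize}
This is Koll\'ar's theory \cite[Sections 4.4 and 4.5]{Ko}. For
generalized pairs see \cite[Sections 3, 4 and 6]{LX} and
\cite[2.6--2.8]{X}.
\end{say}

\begin{say}[Nef reduction, \cite{B+}]\label{nefred}
A nef divisor $L$ on a normal projective variety $X$ has an almost
holomorphic fibration $f:X\dashrightarrow Y$ with $L$-trivial general
fibers, which contracts every $L$-trivial curve through a very general
point. If $L$ satisfies (T), it is torsion on the generic fiber by Lemma
\ref{formal}. Flattening and Zariski's lemma then give
$L\sim_\Q f^*L_Y$ on suitable smooth models. The divisor $L_Y$ is nef and
satisfies (T), and $Y$ is not covered by $L_Y$-trivial curves. Moreover
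$L$ is abundant if and only if $L_Y$ is big
(cf.~\cite[Proposition 2.1]{Ka}).
\end{say}

\begin{say}[Subsheaves of the cotangent sheaf]\label{cp}
If $X$, $\Delta$, $M$ and $N$ are as in Theorem \ref{crit}, then
$c_1(\mathcal S)\preceq N$ for every subsheaf
$\mathcal S\subset\Omega_X$. Indeed, by \cite[Theorem 1.3]{CP}, quotients
of the orbifold cotangent bundle of a log smooth lc pair with
pseudo-effective log canonical class have non-negative degree on movable
curve classes. Apply this after representing $M+\varepsilon A$ by a
general boundary, and let $\varepsilon\to0$. By resolving, the same holds
on a $\Q$-factorial klt variety with $N=K_X+M$. On a normal variety,
$\Omega$ always denotes the sheaf of reflexive differentials.
\end{say}

\begin{say}[Adjunction]\label{adj}
Let $V$ be the normalization of a subvariety of a normal $\Q$-factorial
projective variety $X$. Then $\Theta|_V-K_V$ is $\Q$-linearly equivalent
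to an effective divisor in two cases: when the subvariety is a prime
divisor $D$ and $\Theta=K_X+D$ (\cite[Section 4.1]{Ko}), and when it is
the closure of a general leaf of an algebraically integrable foliation
$\cF$ and $\Theta=K_\cF$ (\cite[Section 3]{AD}).
\end{say}

\section{Critical pairs with an effective divisor}\label{eff}

From now on $S$ is a point.

\begin{lem}\label{compare}
Let $\alpha=L^\nu A^{n-\nu-1}$ be a test class on a normal projective
variety $X$.
\begin{itemize}
\item[(1)] Let $A$ be ample, and $D$ a pseudo-effective $\Q$-Cartier
divisor with $D\cdot\alpha=0$. Then $D\cdot\beta=0$ for every movable
curve class $\beta$ with $L\cdot\beta=0$.
\item[(2)] Let $X$ be smooth, and $M$ a movable class with
$M\cdot\alpha=0$. Then $M\preceq cL$ for some $c>0$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $\nu\geq 1$. Fix $\varepsilon>0$ and put
$P=rL+\varepsilon A$. Then $P^n$ grows like $r^\nu$.

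(1) Choose $a>0$ with $aA+D$ ample. Then $(P+aA)-(P-xD)$ is ample for
$0\leq x\leq1$. If $D$ is effective, successive restriction to a Cartier
multiple of $D$ therefore gives
$$\operatorname{vol}(P-D)\geq P^n-n(P+aA)^{n-1}\cdot D.$$
By continuity this holds for pseudo-effective $D$. The last term is
$O(r^{\nu-1})$, so $D\preceq P$ for large $r$. Hence
$D\cdot\beta\leq\varepsilon A\cdot\beta$ for every $\varepsilon$.

(2) Apply Siu's inequality \cite[Theorem 2.2.15]{La} to nef classes whose
push-forwards tend to $M$. It gives $xM\preceq P$ whenever
$nxP^{n-1}\cdot M<P^n$. Since $P^{n-1}\cdot M=O(r^{\nu-1})$, we can take
$x=r/c$ with $c$ fixed. Divide by $r$ and let $r\to\infty$.
\end{proof}

\begin{defn}[Critical pair]\label{critical}
Let $L$ be a nef divisor on a projective variety $X$. We call $(X,L)$
\emph{critical} if
\begin{itemize}
\item[(i)] $L$ satisfies (T) and is not big,
\item[(ii)] $X$ is not covered by $L$-trivial curves, and
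\item[(iii)] on some resolution $X'$, every movable class $M$ with
$M\preceq K_{X'}+tL$ for some $t$ satisfies $M\preceq cL$ for some $c$.
\end{itemize}
\end{defn}

Condition (iii) passes to higher resolutions by the negativity lemma. By
Lemma \ref{compare} (2), it holds if $X$ is normal and
$K_X\cdot\alpha\leq0$ for a test class with $A$ ample. If $(X,L)$ is
critical and $L'$ is a nef divisor with (T) such that $L\preceq cL'$ and
$L'\preceq cL$ for some $c>0$, then $(X,L')$ is critical.

\begin{lem}\label{sub}
Let $(X,L)$ satisfy {\rm(i)} and {\rm(ii)}, with $X$ normal, and let
$\alpha$ be a test class with $A$ ample. Let $\Theta$ be $\Q$-Cartier
with $\Theta\cdot\alpha=0$ and $\Theta+tL$ pseudo-effective for some $t$.
Let $V$ be the normalization of a subvariety through a very general
point, such that $\Theta|_V-K_V$ is $\Q$-linearly equivalent to an
effective divisor. Then $K_V\cdot\beta\leq0$ for every product $\beta$ of
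$\dim V-1$ nef divisors on $V$ with $L\cdot\beta=0$. If $L|_V$ is not
big, then $(V,L|_V)$ is critical.
\end{lem}

\begin{proof}
The image of $\beta$ in $X$ is movable, so $\Theta\cdot\beta=0$ by Lemma
\ref{compare} (1). For (iii), take $\beta$ to be a test class of $L|_V$.
Condition (ii) holds because a very general point of $V$ is very general
in $X$.
\end{proof}

\begin{thm}\label{none}
There are no critical pairs.
\end{thm}

\begin{lem}\label{implies}
Theorem \ref{none} in dimension $\leq n$ implies Theorem \ref{crit} in
dimension $n$.
\end{lem}

\begin{proof}
Blowing up $X$ and adding the exceptional divisors to $\Delta$, we may
assume that the map $f:X\to Y$ of \ref{nefred} is a morphism. Suppose
that $L_Y$ is not big. By \ref{cp}, $f^*K_Y\preceq N$. So a movable class
$M'\preceq K_Y+tL_Y$ has $f^*M'\cdot\alpha=0$. Write $M'$ as a limit of
push-forwards of nef classes $M_j$. The negativity lemma gives
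$f^*M_j\cdot\alpha\to0$. Choose $A_Y$ ample with $f^*A_Y\preceq A$. Then
$$f^*M_j\cdot\alpha\geq(A^{\dim F}\cdot F)\,
\bigl(M_j\cdot L_Y^\nu A_Y^{\dim Y-\nu-1}\bigr),$$
where $F$ is a general fiber. Thus $M'$ is zero on a test class of $L_Y$.
By Lemma \ref{compare} (2), $(Y,L_Y)$ is critical, a contradiction.
\end{proof}

\begin{prop}\label{effective}
Assume that there are no critical pairs of dimension $<n$. Then there is
no critical pair $(X,G)$ of dimension $n$ with $G$ effective.
\end{prop}

\begin{proof}
Suppose there is one, and put $\nu=\nu(G)$, so that $1\leq\nu<n$. We
fiber a part of $G$ by $G$-trivial subschemes and deform a fiber out of
$G$. This will contradict (ii).

\step1 Let $D$ be the support of $G$. Pass to a log resolution and apply
\ref{mmp} with $\Delta=D$, $M=0$ and $G$ Cartier. By (iii) applied to
$P_\sigma(K_X+D+tG)$, we may assume that $(X,D)$ is $\Q$-factorial dlt and
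that $N=K_X+D+tG$ is movable with $N\preceq cG$. Fix an ample $A$. For a
component $T$ of $D$, the class $N|_T$ is pseudo-effective. Since
$N\cdot G^\nu A^{n-\nu-1}=0$, it follows that
\begin{equation}\label{zero}
N\cdot G^{\nu-1}A^{n-\nu-1}\cdot T=0.
\end{equation}
Also $\nu(G|_T)\leq\nu-1$, with equality for at least one component. Call
a stratum $T$ of $D$ \emph{main} if $\nu(G|_T)=\nu-1$.

Let $T$ be a main component, and write $K_T+D_T=(K_X+D)|_T$. By
\eqref{zero} and Lemma \ref{implies}, $G|_T$ is abundant. So its nef
reduction $T\dashrightarrow Z_T$ has $\dim Z_T=\nu-1$. The main strata in
$T$ are exactly those which dominate $Z_T$. On a very general fiber,
$K_T+D_T$ is pseudo-effective and has $A$-degree zero by \eqref{zero}.
Hence it is numerically trivial over a dense open subset of $Z_T$. Over
that subset \ref{springs} applies, with nef part $-(K_T+D_T)$.

\step2 By Lemma \ref{mono}, the links between minimal main strata
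generate a finite groupoid. Take one connected component of it, and let
$R$ be a model of the quotient of one of its objects by its finite group.
By \ref{springs} (2), each main stratum $T$ which contains a stratum of
this component has a well-defined generically finite map
$Z_T\dashrightarrow R$. These maps are compatible with inclusions. A
general fiber of $T\dashrightarrow Z_T$ meets only main strata, and $D$
is seminormal. We obtain an open subset $D^\circ\subset D$ and a proper
morphism $\varphi:D^\circ\to R^\circ$ onto a dense open subset of $R$.
Its fibers are $G$-trivial, and $G$ has numerical dimension
$\dim R=\nu-1$ on the closure of each component of $D^\circ$.

From now on we use only these properties, (T) and (ii). They survive
generically finite covers of $X$, after shrinking $R^\circ$. By a log
resolution and a Kawamata covering, and after dividing $G$ by an integer,
we may assume that $X$ is smooth and $G$ is reduced with simple normal
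crossings. Taking a component of the Stein factorization, we may assume
that $\varphi$ has connected fibers. We choose $R$ smooth and projective
so that the closure of the graph of $\varphi$ in $X\times R$ is flat over
$R$. As $G$ is nef, all fibers of this closure are $G$-trivial.

\step3 Put $\cL=\cO_X(G)$ and $K=\C(R)$, and let $s$ be the section
defining $G$. Let $F$ be the generic fiber of $\varphi$, and $F_k$ the
localization of the scheme $kG$ along $F$. Put
$$\cA_k=\bigoplus_{j\in\mathbb Z}H^0(F_k,\cL^j).$$
By (T), $\cL|_F$ is torsion, say of order $e$. Hence
$\cA_1=K[w^{\pm1}]$ with $\deg w=e$. We claim that every map
$\cA_{k+1}\to\cA_k$ is surjective.

Let $k$ be the first index where this fails. The connecting map
$\partial:\cA_k\to\bigoplus_jH^1(F,\cL^{j-k})$ is a non-zero derivation.
It kills the kernel $s\cA_{k-1}$ of $\cA_k\to\cA_1$, by the minimality of
$k$. So it factors through $\cA_1$. A $K$-linear form
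$\ell:H^1(F,\cL^{-k})\to K$ extends $\cA_1$-linearly to the summands with
$e\mid j$. For a suitable $\ell$, the composite $\theta=\ell\partial$ is a
non-zero derivation of $\cA_1$ of degree zero.

Let $T\to Z$ be a morphism of smooth models representing the nef
reduction of the closure of a component of $D^\circ$. We may assume that
the generically finite map $Z\to R$ is a morphism. For some multiple
$m_0$ of $e$, the bundle $\cL^{m_0}|_T$ is the pull-back of a nef and big
line bundle $\cN$ on $Z$. The derivation $\theta$ extends uniquely to
$\C(Z)[w^{\pm1}]$, and so acts on rational sections of $\cN$. Fix a closed
point $z\in Z$ and a local frame $\tau$ of $\cN$. Multiply $\theta$ by a
non-zero rational function so that it becomes regular at $z$, say
$f\tau\mapsto(v(f)+cf)\tau$ with $v$ a vector field. In Step 4 we prove
\begin{equation}\label{ideal}
c\in v(\Omega_{Z,z}).
\end{equation}
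Granting this, we conclude as in Bott's vanishing theorem. First, $v\neq0$
because $\theta\neq0$. Choose a local one-form $\omega$ with
$\omega(v)=c$. Then $\nabla\tau=\omega\otimes\tau$ is a local connection
whose derivative along the symbol of $\theta$ is $\theta$. The differences
of these connections form a \v Cech cocycle of one-forms which represents
$c_1(\cN)$, up to a non-zero constant. All these forms kill the symbol of
$\theta$. So any wedge product of $\dim Z$ of them is zero, and
$c_1(\cN)^{\dim Z}=0$. This contradicts the bigness of $\cN$.

\step4 We prove \eqref{ideal}. By formal smoothness, $K$ lifts to a
subfield of $H^0(F_k,\cO)$. This gives a map $F_k\to R$. Blow up the
schematic closure of $F_{k+1}$ in $X$ along a suitable subscheme disjoint
from $F$. We get a projective scheme $Y'$ in which $F_{k+1}$ is
schematically dense, and such that $F_k\to R$ extends to a morphism
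$\psi:Y''\to R$ on the schematic closure $Y''$ of $F_k$. The ideal $J$ of
$Y''$ in $Y'$ has square zero. Let $b\in R$ be the image of $z$, with
maximal ideal $\mathfrak m$. The fiber $\psi^{-1}(b)$ is $G$-trivial by the
choice of $R$. So for some $m=m_0m_1$, the bundle $\cL^m$ has a generator
$u$ on the completion of $Y'$ along this fiber.

Consider the connecting map between coherent sheaves on $R$,
$$\partial:\psi_*(\cL^m|_{Y''})\longrightarrow R^1\psi_*(J\otimes\cL^m).$$
By the theorem on formal functions, the connecting map of the completed
sequence extends $\partial$ to the completed stalks at $b$. It kills $u$.
It is $\mathfrak m$-adically continuous, by the Leibniz rule.
Approximating $u$, we find for every $a$ a section $u_a$ of
$\psi_*(\cL^m|_{Y''})$ near $b$ which generates $\cL^m$ along the fiber and
has $\partial u_a\in\mathfrak m^aR^1\psi_*(J\otimes\cL^m)$. The form $\ell$
has bounded denominators on this finitely generated module. On $T$ we can
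write $u_a=f_a\tau^{m_1}$ with $f_a$ a unit of $\cO_{Z,z}$. Therefore
$$v(f_a)+m_1cf_a\in\mathfrak m_z^{a-a_0}$$
with $a_0$ independent of $a$. Krull's intersection theorem gives
\eqref{ideal}. The claim of Step 3 is proved.

\step5 Lift $w$ and a transcendence basis $x_1,\dots,x_{\nu-1}$ of $K$
compatibly to all $\cA_k$. For very general $b\in R^\circ$, all the lifts
are defined along $F_b=\varphi^{-1}(b)$. The $\nu$ functions
$\tilde x_i-x_i(b)$ and $s^e/\tilde w$ on the formal completion of $X$
along $F_b$ cut out a scheme $F'$ with support $F_b$. This has codimension
$\nu$, so they form a regular sequence. Thus the completion is flat over
$\C[[y_1,\dots,y_\nu]]$, and we get a morphism from the spectrum of this
ring to the Hilbert scheme of $X$. The universal family over the closure
of its image dominates $X$, because its schematic image contains every
thickening of $F_b$. The members near $F'$ are $G$-trivial and of pure
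dimension $n-\nu>0$. This contradicts (ii).
\end{proof}

\section{Critical pairs in general}\label{general}

\begin{say}[Successive minima]\label{minima}
Let $P$ be an ample divisor on a normal projective variety $Y$ of
dimension $N$, and $x$ a very general point. A \emph{leading form of level
$m$} is the lowest order term at $x$ of a non-zero section of $mP$.
Products of leading forms are leading forms. A section of order $k$ at $x$
extends to a family of sections of order $k$ at nearby points $y$.
Differentiating in $y$, we see that non-zero partial derivatives of leading
forms are leading forms of the same level. So for $0\neq v\in T_xY$ we can
put
$$\|v\|=\sup\{j/m:\partial_v^jF\neq0\}=\sup\{\deg F/m:F(v)\neq0\},$$
where $F$ runs over the leading forms of all levels $m$. The sets
$\{\|v\|\leq t\}$ are Zariski closed. Let $\lambda_j=\lambda_j(P)$ be the
least $t$ for which this set spans a space of dimension $\geq j$.

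Let $B_x(t)$ be the common zero set of the sections of all $mP$ with order
$\geq tm$ at $x$. Its tangent cone at $x$ lies in $\{\|v\|\leq t\}$. Hence
$\dim_xB_x(t)<j$ for $t<\lambda_j$. Together with the description of
Seshadri constants by jets \cite[Theorem 5.1.17]{La}, this shows that
$\lambda_1$ is the Seshadri constant of $P$ at $x$.

If $\dim_xB_x(t_j)<j$ for $d<j\leq N$, we can choose successively
\begin{equation}\label{cut}
0\leq D_N,\dots,D_{d+1}\sim_\Q P,\qquad
\operatorname{mult}_xD_j\geq t_j,\qquad \dim_x\bigcap D_j=d.
\end{equation}
For $d=0$, B\'ezout's inequality gives $\prod t_j\leq P^N$. On the other
hand, in a basis with $\|v_j\|=\lambda_j$, a leading form of level $m$ has
degree $\leq\lambda_jm$ in the $j$-th variable. Therefore
\begin{equation}\label{vol}
\prod\lambda_j\leq P^N\leq N!\prod\lambda_j,\qquad
\operatorname{mult}_xD\leq\sum\lambda_j\quad\text{for }0\leq D\sim_\Q P.
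\end{equation}
We also use the differentiation lemma (\cite{EKL}; see also \cite{AI}): a
section of $mP$ with order $\geq t'm$ at $x$ has order $\geq(t'-t)m$ along
every component of $B_x(t)$ through $x$.
\end{say}

\begin{prop}\label{gap}
There is a constant $C=C(N)$ with the following property. In \ref{minima},
let $Y$ be $\Q$-factorial, and let $\alpha$ be a product of $N-1$ nef
Cartier divisors such that $\Omega_Y$ is $\alpha$-semistable of degree
zero. Assume that $\lambda_{d+1}>C(\lambda_d+P\cdot\alpha)$ for some
$1\leq d<N$. Then there is an algebraically integrable foliation $\cF$ of
rank $d$, invariant under the automorphisms of $(Y,P)$, such that
$$K_\cF\cdot\alpha=0\qquad\text{and}\qquad P^d\cdot V\leq C\lambda_d^d$$
for the closure $V$ of a general leaf.
\end{prop}

\begin{proof}
Let $\cF_x$ be the span of the vectors with $\|v\|<\lambda_{d+1}$. It has
dimension $d$. The same definition at the geometric generic point is
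Galois invariant, so it gives a saturated subsheaf $\cF\subset T_Y$
invariant under automorphisms.

Put $t=2N!\lambda_d$. We may assume $\lambda_{d+1}>3t$. If
$\dim_xB_x(t)<d$, then \eqref{cut} gives
$t\prod_{j\neq d}\lambda_j\leq P^N$, contrary to \eqref{vol}. So $B_x(t)$
has a component $V$ of dimension $d$ through $x$, with tangent cone
$\cF_x$. It is also a component of $B_x(2t)$. For very general $y\in V$,
the differentiation lemma gives $B_y(t)\subset B_x(2t)$. Hence $B_y(t)=V$
near $y$, and $T_yV=\cF_y$. Thus $\cF$ is a foliation and $V$ is the
closure of a leaf. In \eqref{cut} take $t_j=2\lambda_j/3$. Then $D_j$ has
multiplicity $\geq\lambda_j/3$ along $V$, so
$(P^d\cdot V)\prod_{j>d}(\lambda_j/3)\leq P^N$. By \eqref{vol} this gives
the degree bound.

Let $\cN\subset\Omega_Y$ be the conormal sheaf of $\cF$, and
$\mathcal Q=\Omega_Y/\cN$. The number
$\delta=K_\cF\cdot\alpha=\deg\mathcal Q=-\deg\cN$ is a non-negative
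integer. Suppose $\delta\geq1$. Let $\cN''=\cN/\cN'$ be the last
Harder--Narasimhan quotient of $\cN$. Semistability of $\Omega_Y$ gives
$$\mu_{\max}(\cN')\leq0,\qquad\mu_{\max}(\cN'')\leq-\delta/N,\qquad
\mu_{\max}(\mathcal Q)\leq\delta.$$
Filter the trivial sheaf $H^0(mP)\otimes\cO_Y$ by the order of vanishing
at the variable point. Refine this by the $\cN'$-adic order $a$ of the
leading form, and then by the $\cN''$-adic order $b$. Outside codimension
two, the graded pieces embed in
$$\Sym^a\cN'\otimes\Sym^b\cN''\otimes\Sym^c\mathcal Q\otimes\cO(mP).$$
Here $c\leq d\lambda_dm$, since this bounds the degree of a leading form in
the directions of $\cF_x$. The degrees of the pieces add up to zero, and
$\mu_{\max}$ is additive on tensor products (\cite{GKP}). If $\bar b$ is the
average of $b$ weighted by rank, we obtain
\begin{equation}\label{slope}
0\leq mP\cdot\alpha-\bar b\,\delta/N+d\lambda_dm\delta.
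\end{equation}

To bound $\bar b$ from below, take $v\notin\cF_x$ killed by $\cN'_x$. Then
$\|v\|\geq\lambda_{d+1}$. So some section $\sigma$ of some $m_0P$ has a
leading form of degree $\geq\frac34\lambda_{d+1}m_0$ which is non-zero at
$v$. For this section $a=0$ and $b\geq\frac12\lambda_{d+1}m_0$. The triple
$(a,b,c)$ is additive on products. So for $m=2lm_0$, every non-zero element
of $\sigma^lH^0(lm_0P)$ has $b\geq\lambda_{d+1}m/4$. For large $l$ this
subspace has dimension at least $2^{-N-1}h^0(mP)$. Hence
$\bar b\geq2^{-N-3}\lambda_{d+1}m$. This contradicts \eqref{slope} if $C$
is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{none}]
Suppose that critical pairs exist. Choose one, $(X,L)$, with $n=\dim X$
minimal and then with $\nu=\nu(L)$ maximal. We have $1\leq\nu<n$. We shall
contradict Proposition \ref{effective}.

By \ref{mmp} and (iii), we may assume that $X$ is $\Q$-factorial klt, $L$
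is Cartier, and $0\preceq K_X+tL\preceq cL$. Fix a very ample $A$ and the
corresponding test class $\alpha$. By \ref{cp}, $\Omega_X$ is
$\alpha$-semistable of degree zero, and $K_\cF+tL$ is pseudo-effective for
every foliation $\cF$.

Call a prime divisor $D$ \emph{null} if $D\cdot\alpha=0$. Then $L|_D$ is not
big. By \ref{adj}, Lemma \ref{sub} and the minimality of $n$, no null
divisor passes through a very general point. So \emph{there are only
countably many null divisors}.

\step1 Choose a sequence of divisors $P=rL+sA$ with $r\to\infty$,
$s\to0^+$ and $1\leq P^n\leq2$. We pass freely to subsequences. We claim
that all $\lambda_j(P)$ stay between two positive constants.

Otherwise \eqref{vol} shows that $\lambda_{d+1}/\lambda_d\to\infty$ for
some $d$. We have $\lambda_1\geq s$, $P\cdot\alpha=sA\cdot\alpha$, and
$\lambda_n\leq P\cdot A^{n-1}=O(r)$. Proposition \ref{gap} gives a foliation
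with $K_\cF\cdot\alpha=0$ whose general leaves satisfy
$r^dL^d\cdot V\leq C\lambda_d^d=o(r^d)$. So the integer $L^d\cdot V$ is zero
for large $r$. By \ref{adj} and Lemma \ref{sub}, $(V,L)$ is critical. This
contradicts the minimality of $n$.

In particular, the Seshadri constants are bounded below. So subvarieties
through a very general point of $(X,P)$, or of $(X\times X,P_1+P_2)$, have
degrees bounded below by a positive constant. Here and below, subscripts
$1,2$ on divisors and sheaves of $X$ denote pull-backs from the two factors.

\step2 Let $Z=\mathbb P(\cO(L_1)\oplus\cO(L_2))\to X\times X$, with
tautological class $\xi$ and disjoint sections $\Sigma_i\sim\xi-L_i$. It is
klt and $\Q$-factorial (\cite{BGS}), and $\Gm$ acts on its fibers. Put
$$H=\xi+L_1+L_2,\qquad P_Z=P_1+P_2+r\xi=rH+s(A_1+A_2).$$
The divisor $H$ is nef and not big, and satisfies (ii). It satisfies (T):
on an $H$-trivial curve both $L_i$ are torsion, so $\xi$ is semi-ample
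there. We have $K_Z=K_1+K_2+L_1+L_2-2\xi$, where $K_i$ is the pull-back of
$K_X$. So $0\preceq K_Z+t'H\preceq c'H$ for some $t',c'$. Fix a test class
$\alpha_Z$ of $H$, defined by an ample Cartier divisor. As on $X$, the sheaf
$\Omega_Z$ is $\alpha_Z$-semistable of degree zero, and $K_\cF+t'H$ is
pseudo-effective for every foliation $\cF$. Moreover $P_Z$ is ample,
$P_Z^{2n+1}\geq r$, and $P_Z\cdot\alpha_Z\to0$.

We claim that $\lambda_1(P_Z)$ is bounded (cf.~\cite[Section 7]{CaP}).
Suppose not, and fix a large integer $q$. For large $r$, and then for large
divisible $m$, the sections of $mP_Z$ generate jets of order $k=qm$ at a
general point. Choose $\rho=\binom{k+2n+1}{2n+1}$ eigenvectors of $\Gm$
whose jets there form a basis. Their Wronskian is a non-zero eigensection
of the determinant of the bundle of $k$-jets. Its divisor $\mathsf W$ is
$\Gm$-invariant, and
$$\mathsf W\sim_\Q\rho m(P_Z+q'K_Z),\qquad q'=q/(2n+2).$$

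The diagonal of $X\times X$ lifts to $Z\setminus(\Sigma_1\cup\Sigma_2)$. On
the lift, $P_Z$ restricts to $2P+rL$. Over $X_{\rm reg}$ its conormal bundle
is an extension with pieces $\Omega_X$ and $\cO_X$. So vanishing to order
$2k$ along the lift imposes at most
\begin{equation}\label{count}
\sum_{i\leq j<2k}h^0\bigl(X_{\rm reg},\Sym^i\Omega_X\otimes\cO(m(2P+rL))\bigr)
\end{equation}
conditions. Let $\mathsf C\subset X_{\rm reg}$ be a general complete
intersection curve of members of $|lP|$, with $l$ large and divisible. By
\ref{cp} and the Mehta--Ramanathan theorem,
$\mu_{\max}(\Omega_X|_{\mathsf C})\leq cL\cdot\mathsf C\leq(c/r)P\cdot\mathsf C$.
For $r\geq2qc$, each bundle in \eqref{count} therefore has
$\mu_{\max}\leq4mP\cdot\mathsf C$ on $\mathsf C$. Filtering by the order of
vanishing along $\mathsf C$, we bound its $h^0$ by its rank times
$(4m/l+1)^{n-1}(4ml^{n-1}P^n+1)$. For $m\gg0$, the sum \eqref{count} is thus
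at most $C_nq^{n+1}m^{2n+1}$, where $C_n$ depends only on $n$. This is less
than $\rho/2$ if $q$ is large. After a change of basis, half of our sections
vanish to order $2k$ along the lift. Hence $\mathsf W$ has multiplicity
$\geq k\rho/2$ along it.

Restrict $\mathsf W$ over $X\times\{y\}$ for very general $y$. By invariance
we get $D+a_1\Sigma_1+a_2\Sigma_2$, where $a_i\geq0$ and $D\geq0$ comes from
$X$, with $\operatorname{mult}_yD\geq k\rho/2$. Comparing classes gives
$a_1\leq\rho mr$ and, for large $r$,
$$D\sim_\Q\rho m\bigl(P+q'(K_X+L)\bigr)+a_1L\preceq3\rho mP.$$
So $4\rho mP-D$ is big, and \eqref{vol} gives $q/2\leq4\sum\lambda_j(P)$. For
large $q$ this contradicts Step 1.

\step3 By Step 2 and \eqref{vol}, there is $d\geq1$ such that
$\lambda_d(P_Z)$ is bounded and $\lambda_{d+1}(P_Z)\to\infty$. Proposition
\ref{gap} gives $\Gm$-invariant foliations $\cF$ on $Z$ with
$K_\cF\cdot\alpha_Z=0$ and with leaves of bounded $P_Z$-degree. Fix a large
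$r$, and let $W$ be the normalized closure of a very general leaf. Since
$P_Z-rH$ is ample, $H|_W$ is not big. By Lemma \ref{sub}, $(W,H)$ is
critical, so $d\geq n$. The map $W\to X\times X$ is generically finite onto
its image. Otherwise, by Step 1, the degree of $W$ would be at least a
constant times $r$.

Suppose that a projection $W\to X$, say the second, has a general fiber with
a component $V$ of positive dimension. The degree of $W$ is at least the
product of the degrees of $V$ and of the image of $W$. So $V$ has bounded
degree by Step 1. As $K_V=K_W|_V$, Lemma \ref{sub} shows that $(V,H)$ is
critical. Hence $\dim V=n$. On $V$ we have $L_1\sim\Sigma_2-\Sigma_1$. By
Lemma \ref{formal} (3), $G=\Sigma_2|_V$ is nef and satisfies (T). Since
$G\preceq H|_V\preceq2G$, the pair $(V,G)$ is critical. This contradicts
Proposition \ref{effective}.

Therefore $d=n$, and both projections $p_i:W\to X$ are generically finite.
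The maximality of $\nu$ gives $\nu(H|_W)=\nu$. Hence $H\cdot p_i^*\alpha=0$.
Lemmas \ref{compare} (2) and \ref{sub} now give
\begin{equation}\label{both}
H|_W\preceq c''L_i|_W,\qquad K_W\cdot p_i^*\alpha\leq0\qquad(i=1,2)
\end{equation}
for some $c''$. Let $X_i(W)\to X$ be the finite part of the Stein
factorization of $p_i$. Since $K_X\cdot\alpha=0$, its branch divisors are
null. By purity, and since fundamental groups of varieties are finitely
generated, \emph{only countably many covers $X_i(W)$ occur}.

\step4 Let $\widehat X\to X$ be the $\Gm$-torsor of $L$. Let $\mathcal E$ be
the Atiyah algebra of $L$ on $X_{\rm reg}$, that is, the sheaf of invariant
vector fields on $\widehat X$. We have
$Z\setminus(\Sigma_1\cup\Sigma_2)=(\widehat X\times\widehat X)/\Gm$. The
pull-back of $\cF$ to $\widehat X\times\widehat X$ corresponds to a saturated
subsheaf $\mathcal G\subset\mathcal E_1\oplus\mathcal E_2$. By Step 3, both
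maps $\mathcal G\to\mathcal E_i$ are generically isomorphisms. Let $E_i$ be
the divisors of their determinants. On $Z$ we have
$E_i\sim K_\cF+\Sigma'-K_i$ with $0\leq\Sigma'\leq\Sigma_1+\Sigma_2$. So
$E_i\cdot\alpha_Z=0$. Apply Lemma \ref{compare} (1) to
$\beta=\xi L_1^\nu A_1^{n-\nu-1}A_2^n$ and to the symmetric class. It shows
that $E_i$ meets general slices $X\times\{y\}$ and $\{x\}\times X$ in sums of
null divisors. By countability, each component of $E_i$ is the pull-back of
a null divisor from one factor.

Let $U$ be $X_{\rm reg}$ minus these null divisors. Over $U\times U$, the
sheaf $\mathcal G$ is the graph of an isomorphism
$\mathcal E_1\simeq\mathcal E_2$. In particular $\mathcal E|_U$ is trivial.
Also $\cO(U)=\C$, since the level sets of a non-constant function would give
uncountably many null divisors. So the isomorphism has a constant matrix.
Thus there are frames $(v_j)$ and $(v_j')$ of $\mathcal E|_U$ such that
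$\mathcal G$ is spanned by the pairs $(v_j,v_j')$.

\step5 The stabilizer of a general leaf in $\Gm$ is finite. Dividing $Z$ by
it amounts to replacing $L$ by a multiple. The conclusions of Steps 3 and 4
are preserved, and $W$ is now birational to its image in $X\times X$. So
each very general leaf defines a $\Gm$-equivariant birational map
$\psi_W:\widehat X_1(W)\dashrightarrow\widehat X_2(W)$ between the
pulled-back torsors, which sends $v_j$ to $v_j'$. By Step 3 there is a set
$\mathcal W$ of such leaves, not contained in countably many proper
subvarieties of $Z$, on which $X_1(W)=X'$ and $X_2(W)=X''$ are constant. Fix
$W_0\in\mathcal W$ and put $g_W=\psi_{W_0}^{-1}\psi_W$.

The $g_W$ belong to the group of equivariant birational self-maps of
$\widehat X'$ which preserve all $v_j$. The graph of such a map is tangent
to the fields $(v_j,v_j)$, so at most one of these graphs passes through a
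general point of $\widehat X'\times\widehat X'$. The graphs form countably
many algebraic families. By the choice of $\mathcal W$, one of the families
dominates $\widehat X'\times\widehat X'$. Fix a general point $o$. For general
$y$ there is then a unique such map $g$ with $g(o)=y$, and $y\cdot z=g(z)$ is
a birational group law. By Weil's theorem \cite{W}, $\widehat X'$ is
birational to a connected algebraic group $\widehat\Gamma$ on which the $v_j$
are left invariant. Our self-maps are left translations, and $\Gm$ is a
central subgroup. Put $\Gamma=\widehat\Gamma/\Gm$, and let $\cL$ be the line
bundle of the torsor $\widehat\Gamma\to\Gamma$.

Remove from $U$ the branch divisors of $X'\to X$, which are null, and let
$U'\subset X'$ be its inverse image. On $\widehat U'$ the coframe dual to
$(v_j)$ satisfies the Maurer--Cartan equations. So it is locally induced by
local biholomorphisms to $\widehat\Gamma$. These agree with our birational
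map up to left translation. Hence that map is an open immersion on
$\widehat U'$. We obtain $U'\subset\Gamma$ and $\cO(L)|_{U'}=\cL|_{U'}$.

\step6 The trace of the b-divisor $L$ on $\Gamma$ is $\cL(E)$ for a divisor
$E$ supported off $U'$. We claim that $E=0$. The map $g_W$ induces a rational
isomorphism between $L$ and $g_W^*L$. On $U'$ its divisor is $\pm g_W^*E$. On
the other hand, this b-divisor is an integral combination of the effective
divisors $\Sigma_i|_W$ and $\Sigma_i|_{W_0}$, where we identify $W$ with $X'$
by $p_1$, and $W$ with $W_0$ through $X''$. By \eqref{both}, each of these
four divisors is $\preceq$ a multiple of $L$. So their traces on $X'$ lie over
null divisors. Thus, for all $W\in\mathcal W$, the components of $g_W^*E$
belong to one countable set. If $E\neq0$, the $g_W$ lie in countably many
cosets of the stabilizer of a component of $E$. This contradicts the choice
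of $\mathcal W$.

Let $\iota$ be the inversion of $\Gamma$. The inversion of $\widehat\Gamma$
gives $\iota^*\cL\simeq\cL^{-1}$. Hence $L'=L+\iota^*L$ is linearly equivalent
to a b-divisor with zero trace on $\Gamma$. It is nef and satisfies (T). On a
suitable resolution of $X'$, write this b-divisor as $G-G'$ with $G,G'$
effective and disjoint. By Lemma \ref{formal} (3), $G$ is nef and satisfies
(T). Its trace on $X'$ is supported off $U'$, so $G\cdot\alpha=0$. By Lemma
\ref{compare} (2), $G$ is $\preceq$ a multiple of $L$. Also
$L\preceq L'\preceq G$. The pair $(X',L)$ is critical because
$K_{X'}\cdot\alpha=0$. So $G$ defines a critical pair of dimension $n$, which
contradicts Proposition \ref{effective}.
\end{proof}

By Lemma \ref{implies}, this proves Theorem \ref{crit}, and with it Theorem
\ref{main}.

\section{Comments on the hypotheses}\label{comments}

The following known examples show that Theorem \ref{main} cannot be
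simplified.

\begin{say}
Non-reduced curves are needed. In Serre's example, $X=\mathbb P(\mathcal V)$
for the non-split self-extension $\mathcal V$ of $\cO$ on an elliptic curve.
The divisor $H=-K_X$ is nef and not semi-ample. There is only one integral
$H$-trivial curve, and $H$ is trivial on it.
\end{say}

\begin{say}
For lc pairs, (T) cannot be replaced by log abundance. Blow up twelve very
general points on a nodal plane cubic. Let $B$ be the strict transform of
the cubic, and $H$ the sum of $B$ and the pull-back of a line. Then
$K_X+B\sim0$, and $H$ is nef, big, and trivial on the normalization of $B$.
But $H|_B$ is not torsion.
\end{say}

\begin{say}
Condition (b) cannot be dropped or replaced by bigness. Let $L$ be Mumford's
strictly nef, non-ample divisor on a ruled surface $Y$. Take
$X=\mathbb P(\cO_Y\oplus\cO_Y(A))$ with $A$ sufficiently ample, and let $H$ be
the pull-back of $L$. Then $H$ is nef and satisfies (T), and $H-K_X$ is big,
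but $H$ is not semi-ample.
\end{say}

\end{document}
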